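\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thms}{Theorem}[section]
\newtheorem{dfs}[thms]{Definition}
\newtheorem{lms}[thms]{Lemma}
\newtheorem{props}[thms]{Proposition}
\newtheorem{cors}[thms]{Corollary}
\newcommand{\tl}{\mathrm{tl}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Prime factorisation for simple nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit simple unital AH algebras with unique trace which are not stably
isomorphic to any tensor product of two non-elementary $C^*$-algebras. These
appear to be the first tensorially prime examples among stably finite, simple,
and nuclear $C^*$-algebras. They are Villadsen algebras of the second type with
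rapid dimension growth, so that a conjectural remark of R{\o}rdam is confirmed
in this regime.

More generally, we prove that a tensor product of $n$ such algebras cannot be
split into more than $n$ non-elementary factors, as in the theorem of Ozawa and
Popa for non-amenable $\mathrm{II}_1$ factors. We deduce a negative answer to
Toms's question of whether a simple nuclear $C^*$-algebra which is not prime must
be an infinite tensor product, and obtain a continuum of primes whose tensor
products have unique factorisation within that family.
\end{abstract}

\maketitle

\section{Introduction}

Amenable operator algebras tend to split. Connes proved in 1976 that an injective
$\mathrm{II}_1$ factor with separable predual is the hyperfinite factor
$\mathcal{R}$ (\cite{Co}), and $\mathcal{R}$ is an infinite tensor product of
copies of itself. The non-elementary simple nuclear $C^*$-algebras which have been
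classified by $\mathrm{K}$-theory and traces all absorb the Jiang-Su algebra
$\cZ\cong\cZ^{\otimes\infty}$ (\cite{JS}), and so they too have as many tensor
factors as one likes. A simple $C^*$-algebra is called \emph{tensorially prime} if
it has no decomposition $B\otimes C$ in which both factors are non-elementary.
How far is this property compatible with nuclearity?

Primes are plentiful in the absence of amenability. Ge showed that the free group
factors are prime (\cite{Ge}). Ozawa and Popa determined the factorisations of a
tensor product of $n$ factors coming from hyperbolic groups, and showed in
particular that it cannot be split into more than $n$ factors of type
$\mathrm{II}_1$ (\cite{OP}). For simple nuclear $C^*$-algebras, the only source of
non-elementary primes known to us is Kirchberg's dichotomy: a simple exact algebra
which is not prime is either stably finite or purely infinite
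(\cite[Theorem 4.1.10]{R1}). R{\o}rdam's algebra containing a finite and an
infinite projection is therefore prime (\cite{R2}). The dichotomy gives nothing in
the stably finite case. R{\o}rdam remarked in \cite{R2} that the algebras of
Villadsen (\cite{V1}, \cite{V2}) are probably prime, but that no proof was known.

Toms showed in \cite{To1} that failure of $\cZ$-stability does not suffice for
primeness. He defined the \emph{growth rank} $\gr(A)$ as the least $n$ for which
$A^{\otimes n}$ is $\cZ$-stable, and realised all of its values. He then asked
whether a simple, unital, and nuclear $C^*$-algebra which is not prime must be an
infinite tensor product of simple, unital, non-type-I algebras. He observed that
no non-$\cZ$-stable separable algebra could be such a product if $\cZ$ embedded
unitally into every simple, unital, nuclear, and non-type-I algebra. But $\cZ$ does not
always embed (\cite{DHTW}), and Robert and R{\o}rdam found infinite tensor products
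of simple AH algebras which are not $\cZ$-stable (\cite{RR}). Other work has given
conditions under which a tensor product is regular. Infinite tensor powers of
unital separable algebras without characters are $\cZ$-stable (\cite{DT} in the
approximately subhomogeneous case, \cite{OA} in general). So is the product of two
simple, separable, nuclear, and non-elementary algebras, one of which has stable rank
one (\cite{Fu}). None of these results prevents a given algebra from being a
tensor product.

In this paper we find such an obstruction. It applies to algebras with unique
trace, whose von Neumann closure in the trace representation is $\mathcal{R}$. The
simplest example is the limit of homogeneous algebras of rank $2^j$ over
\[
\mathbb{CP}^{32}\times\mathbb{CP}^{32^2}\times\cdots\times\mathbb{CP}^{32^j},
\]
in which each connecting map is the direct sum of a coordinate projection and a
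point evaluation twisted by the tautological line bundle on the new factor. This
algebra is prime, as is every algebra stably isomorphic to it, although its sixth
tensor power is $\cZ$-stable.

Our main result, Theorem \ref{main}, concerns a tensor product of $n$ Villadsen
algebras with rapid dimension growth. It says that no algebra stably isomorphic to
this product splits into more than $n$ non-elementary factors. Moreover, each
factorisation gives a partition of the $n$ original algebras, and in the unital
case the partition controls the traces of projections in the new factors. Nothing
is assumed about the form of the new factors. We deduce that the maximal number of
factors can be any natural number, which answers Toms's question. We also obtain
continuum many primes whose tensor products remember their constituents, and primes
of every growth rank $g\geq 6$.

The topological input is the non-vanishing of an Euler class, as in \cite{V2},
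\cite{R2}, and \cite{To1}; see also \cite{To3}, where such a class forces a bundle
map to vanish at a point. In those papers the class obstructs the existence of one
element, or of boundedly many. A tensor decomposition involves infinitely many
elements, and we use the class to control them all at once. A Villadsen algebra has
a compact family of representations on a fixed Hilbert space, and an
infinite-dimensional torus acts on this family. We show that in one of these
representations any given tensor factors are covariant, in a suitable sense, under
the circles making up the torus. Each circle must then belong to a single factor,
and consecutive circles must belong to the same one.

Two limitations should be stated. Our growth condition is not met by the particular
parameters chosen in \cite{V2}, and we do not treat the algebras of \cite{V1}.
Also, unlike Ozawa and Popa, we do not show that an arbitrary factor is stably
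isomorphic to a subproduct of the given primes.

The paper is arranged as follows: section \ref{length} defines the tensor length,
which counts factors; section \ref{vill} describes the algebras and their
representations; section \ref{cov} proves the covariance result; section \ref{fact}
contains the main theorem; section \ref{unique} gives the range of the tensor length
and the unique factorisation result; and section \ref{growth} compares the tensor
length with the growth rank.

\section{The tensor length of a $C^*$-algebra}\label{length}

All tensor products are minimal, and $\cK$ denotes the compact operators on
$\ell^2$. A $C^*$-algebra is \emph{elementary} if it is isomorphic to the compact
operators on some Hilbert space. For simple separable algebras this is the same as
being of type I.

\begin{dfs}
Let $A$ be a simple, separable, and non-elementary $C^*$-algebra. The \emph{tensor
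length} $\tl(A)\in\mathbb{N}\cup\{\infty\}$ is the supremum of those $m$ for which
$A$ is stably isomorphic to a tensor product of $m$ non-elementary $C^*$-algebras.
\end{dfs}

The factors in such a product are automatically simple and separable. If
$\tl(A)=1$, then every algebra stably isomorphic to $A$ is tensorially prime.

\begin{props}\label{basic}
Let $A$ and $A'$ be simple, separable, and non-elementary. Then,
\begin{enumerate}
\item[(i)] $\tl(A\otimes A')\geq\tl(A)+\tl(A')$;
\item[(ii)] $\tl(A)=\infty$ if $A$ is $\cZ$-stable, or if $A$ is an infinite tensor
product of unital infinite-dimensional algebras;
\item[(iii)] if $A$ is unital and $\tl(A)\geq m$, then for some $r$ there is a
hereditary subalgebra of $\mathrm{M}_r(A)$ which is isomorphic to a tensor product
of $m$ infinite-dimensional $C^*$-algebras.
\end{enumerate}
\end{props}

\begin{proof}
(i) and (ii) are immediate. For (iii), we may regard a product
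$B=B_1\otimes\cdots\otimes B_m$ of simple non-elementary algebras as a hereditary
subalgebra of $A\otimes\cK$. Choose non-zero positive contractions $e_k,g_k\in B_k$
with $g_ke_k=e_k$, and put
\[
a=e_1\otimes\cdots\otimes e_m,\qquad g=g_1\otimes\cdots\otimes g_m.
\]
Let $1_r$ be the unit of $\mathrm{M}_r(A)$, where $r$ is so large that
$\|(1-1_r)g\|\leq 1/2$. Then $y=1_ra$ satisfies
\[
0\leq a^2-y^*y=ag(1-1_r)ga\leq\tfrac14a^2.
\]
Thus $y^*y$ and $a$ generate the same hereditary subalgebra, namely
$\bigotimes_k\overline{e_kB_ke_k}$. This is isomorphic to the hereditary subalgebra
generated by $yy^*\in\mathrm{M}_r(A)$. Each $\overline{e_kB_ke_k}$ is
infinite-dimensional, because $B_k$ is simple and non-elementary.
\end{proof}

\section{Villadsen algebras and their representations}\label{vill}

We recall the construction of \cite{V2}, replacing sections of bundles by
equivariant functions. Fix integers $1=n_0<n_1<n_2<\cdots$, each dividing the next.
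For $j\geq1$, fix a connected finite CW-complex $Y_j$ and a principal
$\mathbb{T}$-bundle $S_j\to Y_j$. Let $\xi_j$ be the line bundle over $Y_j$ whose
sections are the continuous functions $f:S_j\to\mathbb{C}$ with $f(tz)=tf(z)$. Let
$D_j$ be the largest integer such that
\[
c_1(\xi_j)^{D_j}\neq0\quad\text{in }H^*(Y_j;\mathbb{Q}).
\]
The model case is the Hopf bundle $S^{2D_j+1}\to\mathbb{CP}^{D_j}$.

Let $H=\bigoplus_{j\geq0}H_j$ be a Hilbert space with $\dim H_0=1$ and
$\dim H_j=n_j-n_{j-1}$ for $j\geq1$. Put $H_{\leq j}=H_0\oplus\cdots\oplus H_j$. For
$t=(t_j)_{j\geq1}$ in $\prod_j\mathbb{T}$, let $U_t$ be the unitary which fixes $H_0$
and acts on $H_j$ as the scalar $t_j$. Set
\[
A_j=\{f\in\mathrm{C}(S_1\times\cdots\times S_j,\cB(H_{\leq j}))\ |\
f(tz)=U_tf(z)U_t^*\text{ for all }t,z\}.
\]
This is the endomorphism algebra of the vector bundle
$\theta_1\oplus\bigoplus_{l=1}^j(n_l-n_{l-1})\xi_l$ over
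$X_j=Y_1\times\cdots\times Y_j$, where $\theta_1$ is the trivial line bundle. In
particular, $A_j$ is homogeneous of rank $n_j$ and has connected spectrum.

Choose points $w_j\in S_1\times\cdots\times S_j$ so that, for each $i$, the images
in $X_i$ of the $w_j$ with $j\geq i$ are dense. Identify $H_{j+1}$ with
$H_{\leq j}\otimes\mathbb{C}^{n_{j+1}/n_j-1}$, and define $\phi_j:A_j\to A_{j+1}$ by
\[
\phi_j(f)(z_1,\ldots,z_{j+1})=f(z_1,\ldots,z_j)\oplus\big(f(w_j)\otimes1\big).
\]
The right hand side is equivariant because $U_t$ is scalar on $H_{j+1}$. We call
$A=\lim(A_j,\phi_j)$ a \emph{Villadsen algebra} with \emph{ranks} $(n_j)$ and
\emph{heights} $(D_j)$, and regard each $A_j$ as a subalgebra of $A$. The algebras in
the range theorem of \cite{To1} are built in this way, using products of spheres and
discs for the $Y_j$. The next lemma is due to Villadsen.

\begin{lms}\label{simple}
$A$ is a simple, unital, and infinite-dimensional AH algebra with a unique tracial
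state. It contains a projection of trace $1/n_j$ for every $j$.
\end{lms}

\begin{proof}
Let $f\in A_i$ be non-zero. For some $j\geq i$ the image of $f$ in $A_j$ is non-zero
at $w_j$. Its image in $A_{j+1}$ then vanishes nowhere, and so is full. This proves
simplicity. For any $j>i$, the image of $f$ in $A_j$ is the direct sum of $f$ and a
constant operator on $H_{\leq j}\ominus H_{\leq i}$. Two tracial states of $A_j$
therefore differ on it by at most $2\|f\|n_i/n_j$, and uniqueness of the trace
follows. Finally, the constant projection onto $H_0$ belongs to $A_j$ and has trace
$1/n_j$.
\end{proof}

Each $z\in\prod_jS_j$ determines a unital representation $\pi_z$ of $A$ on $H$. For
$f\in A_i$, the operator $\pi_z(f)$ leaves $H_{\leq j}$ invariant for every $j\geq i$,
and acts there as the value at $(z_1,\ldots,z_j)$ of the image of $f$ in $A_j$. Thus
$\pi_z(f)$ is the direct sum of $f(z_1,\ldots,z_i)$ and of operators on
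$H_{i+1},H_{i+2},\ldots$ which do not depend on $z$.

We now fix notation for the rest of the paper. Let $A^{(1)},\ldots,A^{(n)}$ be
Villadsen algebras, whose data will carry the corresponding superscripts, and let
$r\in\mathbb{N}$. Put
\[
\cA=\mathrm{M}_r\otimes\bigotimes_{i=1}^nA^{(i)},\qquad
\cA_j=\mathrm{M}_r\otimes\bigotimes_{i=1}^nA_j^{(i)},
\]
\[
\cH=\mathbb{C}^r\otimes\bigotimes_{i=1}^nH^{(i)},\qquad
F_j=\mathbb{C}^r\otimes\bigotimes_{i=1}^nH^{(i)}_{\leq j}.
\]
The algebra $\cA$ is simple, and we write $\tau$ for its tracial state. Let $p_j$ be
the projection onto $F_j$, and put $N_j=\dim F_j$. For $l\geq1$, let $h_{i,l}$ be the
projection on $\cH$ which acts as the projection onto $H^{(i)}_l$ in the $i$th
factor and as the identity in the others.

The torus $T=\prod_{i,l}\mathbb{T}$ acts on the compact space
$Z=\prod_{i,l}S^{(i)}_l$. It also acts on $\cH$, by unitaries which we again call
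$U_t$; the circle with index $(i,l)$ acts by $\exp(\sqrt{-1}\,\vartheta h_{i,l})$,
$\vartheta\in\mathbb{R}$. We call $l$ the \emph{level} of this circle, and write $T_l$ for
the product of the $n$ circles of level $l$. Observe that
\begin{equation}\label{fixed}
p_{l-1}=p_l\prod_{i=1}^n(1-h_{i,l}),
\end{equation}
so that $F_{l-1}$ is the space of $T_l$-fixed vectors in $F_l$.

Taking tensor products of the representations above gives a representation $\pi_z$
of $\cA$ on $\cH$ for each $z\in Z$. It is faithful by simplicity, and has the
following properties:
\begin{enumerate}
\item[(P1)] $z\mapsto\pi_z(a)$ is norm continuous for each $a\in\cA$;
\item[(P2)] $\pi_{tz}(a)=U_t\pi_z(a)U_t^*$;
\item[(P3)] $\pi_z(\cA_j)$ commutes with $p_l$ for $l\geq j$, and with $h_{i,l}$ for
$l>j$;
\item[(P4)] $p_j\pi_z(\cA)p_j=\cB(F_j)$.
\end{enumerate}
The first three can be read off from the description of $\pi_z$ on elementary tensors
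in $\cA_j$, and (P1) and (P2) extend by density. For (P4), note that $\cA_j$ acts on
$F_j$ by a point evaluation.

\begin{lms}\label{ranks}
Let $z\in Z$.
\begin{enumerate}
\item[(i)] Given a non-zero positive $a\in\cA$, there is $j_0$ such that
$\pi_z(a)P\neq0$ for every non-zero projection $P$ commuting with $\pi_z(\cA_{j_0})$.
\item[(ii)] Given a projection $e\in\cA$, there is $j_0$ such that, for every finite
rank projection $P$ commuting with $\pi_z(\cA_{j_0})$, the operator $P\pi_z(e)P$ has
exactly $\tau(e)\,\mathrm{rank}(P)$ eigenvalues greater than $1/2$, counted with
multiplicity.
\end{enumerate}
\end{lms}

\begin{proof}
(i) By simplicity and approximation there are $j_0$ and finitely many
$x_s\in\cA_{j_0}$ with $\sum_sx_s^*ax_s\geq1/2$. If $\pi_z(a)P=0$, then compressing
the image of this inequality by $P$ gives $P=0$.

(ii) Choose $j_0$ and a projection $e'\in\cA_{j_0}$ with $\|e-e'\|<1/4$. The spectrum
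of $\cA_{j_0}$ is connected, so every tracial state on $\cA_{j_0}$ takes the value
$\tau(e')=\tau(e)$ at $e'$. Hence $P\pi_z(e')P$ is a projection of rank
$\tau(e)\,\mathrm{rank}(P)$. It lies within $1/4$ of $P\pi_z(e)P$.
\end{proof}

\begin{dfs}\label{rapid}
The tuple $(A^{(1)},\ldots,A^{(n)})$ has \emph{rapid dimension growth} if
\[
\lim_{j\to\infty}\frac{D_j^{(i)}}{\big(n^{(1)}_{j+1}\cdots n^{(n)}_{j+1}\big)^4}
=\infty,\qquad 1\leq i\leq n.
\]
\end{dfs}

For a single algebra the condition reads $D_j/n_{j+1}^4\to\infty$. It is important
that the height at one stage is compared with the rank at the \emph{next}.

\section{A covariance result}\label{cov}

Order the indices $(i,l)$ first by $l$ and then by $i$. A character $\chi$ of $T$ is
a finitely supported family of integers $\chi_{i,l}$. If $\chi$ is non-trivial, its
\emph{leading index} is the largest $(i,l)$ with $\chi_{i,l}\neq0$. The following
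Borsuk-Ulam theorem is a form of the Euler class computations in \cite{V2} and
\cite{R2}.

\begin{lms}\label{bu}
Let $(f_\nu)$ be a family of continuous functions $Z\to\mathbb{C}$ such that
$f_\nu(tz)=\chi_\nu(t)f_\nu(z)$ for non-trivial characters $\chi_\nu$ of $T$. Suppose
that each $(i,l)$ is the leading index of $\chi_\nu$ for at most $D_l^{(i)}$ values of
$\nu$. Then, the $f_\nu$ have a common zero.
\end{lms}

\begin{proof}
Since $Z$ is compact, we may assume that the family is finite. Choose $j$ so that all
the $\chi_\nu$ are supported in levels at most $j$, and fix the coordinates of $z$ in
higher levels. Then $f_\nu$ becomes a section of a line bundle over
$\prod_iX_j^{(i)}$ whose first Chern class is
\[
\sum_{i,l}(\chi_\nu)_{i,l}\,x_{i,l},\qquad x_{i,l}=c_1(\xi_l^{(i)}).
\]
If there were no common zero, the Euler class of the Whitney sum of these bundles
would vanish. This class is the product of the linear forms above.

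Expand the product as a polynomial in the $x_{i,l}$. Its lexicographically greatest
monomial is the product of the leading variables of the forms. This monomial has a
non-zero coefficient, and by hypothesis its degree in $x_{i,l}$ is at most
$D_l^{(i)}$. By the K\"unneth formula, the monomials satisfying these degree bounds
are linearly independent in rational cohomology, while all other monomials vanish.
The Euler class is therefore non-zero.
\end{proof}

For $j\geq2$ put $G_j=T_{j-1}\times T_j$. This torus acts on $\cB(F_j)$ by
conjugation, so each $x\in\cB(F_j)$ is the sum of its components $x^\chi$, where
$\chi$ runs over the characters of $G_j$. Call a sequence $(x_s)$ in a $C^*$-algebra
\emph{square-summable} if $\sum_s\|x_s\|^2<\infty$. We regard a single element as a
sequence by appending zeros.

\begin{dfs}
A square-summable sequence $(x_s)$ in $\cB(\cH)$ is \emph{balanced at level $j$} if
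\[
\sum_s\lambda\big((p_jx_sp_j)^\chi\big)\,
\overline{\lambda'\big((p_jx_sp_j)^{\chi'}\big)}=0
\]
for all distinct characters $\chi,\chi'$ of $G_j$ and all linear functionals
$\lambda,\lambda'$ on $\cB(F_j)$.
\end{dfs}

\begin{lms}\label{bal}
Let $(x_s)$ be balanced at level $j$.
\begin{enumerate}
\item[(i)] The linear span of the $p_jx_sp_j$ is invariant under $G_j$.
\item[(ii)] If the sequence consists of one self-adjoint element $x$, then $p_jxp_j$
commutes with $U_t$ for all $t\in G_j$.
\item[(iii)] Let $(y_s)$ be square-summable, and suppose that
$p_jy_sp_j=v\,p_jx_sp_j$ for all $s$, where $v\in\cB(F_j)$ is fixed by $G_j$. Then,
$(y_s)$ is balanced at level $j$.
\end{enumerate}
\end{lms}

\begin{proof}
(i) Suppose that $\lambda$ annihilates every $p_jx_sp_j$. The vectors
$\big(\lambda((p_jx_sp_j)^\chi)\big)_s$ in $\ell^2$ are mutually orthogonal as $\chi$
varies, and their sum is zero. Each of them is therefore zero. It follows that the
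span contains all the components $(p_jx_sp_j)^\chi$.

(ii) By (i), $p_jxp_j$ has at most one non-zero component. Self-adjointness forces
the character of this component to be real, and hence trivial.

(iii) This follows from $(vx)^\chi=vx^\chi$.
\end{proof}

Being balanced at a given level is a condition on finitely many scalars, however
many terms the sequence has. This is what allows us to treat entire subalgebras.

\begin{props}\label{balance}
Suppose that $(A^{(1)},\ldots,A^{(n)})$ has rapid dimension growth, and let finitely
many square-summable sequences in $\cA$ be given. Then, there are $z\in Z$ and
$J\geq2$ such that the image of each sequence under $\pi_z$ is balanced at every
level $j\geq J$.
\end{props}

\begin{proof}
Let $c$ be the number of sequences, and choose $J\geq 2$ so that
\[
cN_{l+1}^4\leq D_l^{(i)}\qquad\text{for all }l\geq J-1\text{ and all }i.
\]
Fix an orthonormal basis of $\cH$, each member of which lies in a subspace of the
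form $\mathbb{C}^r\otimes H^{(1)}_{l_1}\otimes\cdots\otimes H^{(n)}_{l_n}$. Each
$F_j$ is spanned by basis vectors, and each basis vector $\eta$ satisfies
$U_t\eta=\omega_\eta(t)\eta$ for a character $\omega_\eta$ of $T$. If $\eta\in F_j$,
then $\omega_\eta$ is supported in levels at most $j$.

For one of the given sequences $(a_s)$ and basis vectors $\eta_1,\ldots,\eta_4$,
define
\[
f(z)=\sum_s\langle\pi_z(a_s)\eta_2,\eta_1\rangle\,
\overline{\langle\pi_z(a_s)\eta_4,\eta_3\rangle}.
\]
The series converges uniformly, so $f$ is continuous by (P1). By (P2) we have
$f(tz)=\chi(t)f(z)$, where
$\chi=\omega_{\eta_1}\overline{\omega_{\eta_2}}\,\overline{\omega_{\eta_3}}\,
\omega_{\eta_4}$. The matrix units of our basis are eigenvectors for $G_j$.
Consequently, $(\pi_z(a_s))$ is balanced at level $j$ precisely when $f(z)=0$ for all
quadruples in $F_j$ such that $\chi$ is non-trivial on $G_j$.

Consider the family of all the functions which arise in this way for some $j\geq J$,
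indexed by the sequence and the quadruple. If such a function has leading index
$(i,l)$, then $l\in\{j-1,j\}$. Thus $l\geq J-1$, and the quadruple lies in $F_{l+1}$.
There are at most $cN_{l+1}^4\leq D_l^{(i)}$ such members of the family, and Lemma
\ref{bu} provides the required $z$.
\end{proof}

The next proposition shows that compression to $F_j$ is multiplicative on a product
of two commuting operators, provided that one of them belongs to a balanced sequence.

\begin{props}\label{compress}
Let $(x_s)$ be balanced at every level $j\geq J$, and let $y\in\cB(\cH)$ commute with
every $x_s$. Then, for all $j\geq J$ and all $s$,
\[
p_jx_syp_j=(p_jx_sp_j)(p_jyp_j)=(p_jyp_j)(p_jx_sp_j).
\]
\end{props}

\begin{proof}
Fix $j\geq J$. We work in the Hilbert space $\ell^2(\mathbb{N},\cB(F_j))$, where
$\cB(F_j)$ has the Hilbert-Schmidt norm $\|\cdot\|_2$. For $l\geq j$ put
\[
\Delta_l=\big(p_j(x_sp_ly-yp_lx_s)p_j\big)_s .
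\]
Since $x_sy=yx_s$, the $s$th term equals $p_j\big(y(1-p_l)x_s-x_s(1-p_l)y\big)p_j$.
Its norm is at most
\[
\|x_s\|\,\big(\|p_jy(1-p_l)\|_2+\|(1-p_l)yp_j\|_2\big).
\]
As $p_j$ has finite rank and $p_l\to1$ strongly, we conclude that $\|\Delta_l\|\to0$.

Let $l>j$. For $I\subseteq\{1,\ldots,n\}$ put
\[
P_I=p_l\prod_{i\in I}h_{i,l}\prod_{i\notin I}(1-h_{i,l}).
\]
These projections sum to $p_l$, and $P_\emptyset=p_{l-1}\geq p_j$ by (\ref{fixed}).
The torus $T_l$ acts on the range of $P_I$ by the character
$\omega_I(t)=\prod_{i\in I}t_{i,l}$. We have
\begin{equation}\label{orth}
\Delta_l=\Delta_{l-1}+\sum_{I\neq\emptyset}\big(p_jx_sP_Iyp_j\big)_s
-\sum_{I\neq\emptyset}\big(p_jyP_Ix_sp_j\big)_s .
\end{equation}
Each term on the right is obtained by applying a fixed linear map to the operators
$p_lx_sp_l$. The map defining $\Delta_{l-1}$ depends only on the component of its
argument on which $T_l$ acts trivially. The maps defining the terms indexed by $I$
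depend only on the components with characters $\overline{\omega_I}$ and $\omega_I$,
respectively. All of these characters of $T_l$ are distinct. Since $T_l\subseteq G_l$
and $(x_s)$ is balanced at level $l$, the terms on the right of (\ref{orth}) are
mutually orthogonal.

It follows that $\|\Delta_l\|$ is non-decreasing in $l$. It tends to zero, so it
vanishes for all $l\geq j$, and so does every term of (\ref{orth}). Summing over $I$
and over $l>j$ gives
\[
p_jx_s(1-p_j)yp_j=0=p_jy(1-p_j)x_sp_j,
\]
and the proposition follows.
\end{proof}

\section{Tensor factorisation}\label{fact}

\begin{thms}\label{main}
Let $(A^{(1)},\ldots,A^{(n)})$ be Villadsen algebras with rapid dimension growth. Let
$B$ be a hereditary subalgebra of
$\cA=\mathrm{M}_r\otimes A^{(1)}\otimes\cdots\otimes A^{(n)}$, and suppose that
\[
B=B_1\otimes\cdots\otimes B_m
\]
for infinite-dimensional $C^*$-algebras $B_1,\ldots,B_m$. Then,
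\begin{enumerate}
\item[(i)] $m\leq n$;
\item[(ii)] if the $B_k$ are unital, there are a partition of $\{1,\ldots,n\}$ into
non-empty sets $I_1,\ldots,I_m$ and positive rational numbers
$\kappa_1,\ldots,\kappa_m$ such that every projection $e\in B_k\subseteq B$ satisfies
\[
\frac{\tau(e)}{\tau(1_B)}\,\kappa_k\prod_{i\in I_k}n_j^{(i)}\in\mathbb{Z}
\qquad\text{for all sufficiently large }j.
\]
\end{enumerate}
\end{thms}

\begin{proof}
We first choose a representation in which the factors are balanced. Compression will
then give tensor decompositions of finite-dimensional spaces, and we shall assign each
circle to one of the factors.

\medskip\noindent
\emph{Step 1: the representation.}
Each $B_k$ is separable. Choose a strictly positive $e_k\in B_k$, and a
square-summable sequence $(b_{k,s})_s$ whose linear span is dense in $B_k$. Put
$a=e_1\otimes\cdots\otimes e_m$. For $b\in B_k$, let $\widehat b\in B$ be the result
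of replacing $e_k$ by $b$ in this tensor, and put $a_k=\widehat{e_k^2}$. Apply
Proposition \ref{balance} to the $2m+1$ sequences
\[
a,\qquad a_k,\qquad(\widehat{b_{k,s}})_s\qquad(1\leq k\leq m)
\]
to obtain $z$ and $J$. Write $\pi=\pi_z$, and let $q$ be the support projection of
$\pi(a)$. The restriction of $\pi$ to $B$ is non-degenerate on $q\cH$. There are
therefore commuting representations $\pi_k$ of the $B_k$ on $q\cH$ with
\[
\pi(b_1\otimes\cdots\otimes b_m)=\pi_1(b_1)\cdots\pi_m(b_m).
\]
They are faithful because $\pi$ is. We extend them by zero on $(1-q)\cH$.

We claim that $(\pi_k(b_{k,s}))_s$ is balanced at every level $j\geq J$. (If the $B_k$
are unital, one may take $e_k=1$, and this is immediate.) For $l\geq J$, Lemma
\ref{bal} (ii) shows that $p_l\pi(a)p_l$ commutes with $G_l$, and hence with $p_{l-1}$
by (\ref{fixed}). So $p_j\pi(a)(p_l-p_{l-1})=0$ whenever $l>j\geq J$, and it follows
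that $\pi(a)$ commutes with $p_j$. The same holds for $\pi(a_k)$. Consequently, $q$
commutes with $p_j$. The projection $q_j=qp_j$ is the support of $\pi(a)p_j$, and so
commutes with $G_j$. Let $E_j$ denote its range.

The operator $\pi(a)$ is invertible on the finite-dimensional space $E_j$, and
$\pi_k(e_k)\pi(a)=\pi(a_k)$. Hence $\pi_k(e_k)$ leaves $E_j$ invariant, and commutes
with $p_j$. Its restriction to $E_j$ is $\pi(a_k)\pi(a)^{-1}$, which commutes with
$G_j$. This restriction is invertible, because the product of the $\pi_k(e_k)$ is
$\pi(a)$. Let $v$ be the inverse on $E_j$ of $\prod_{k'\neq k}\pi_{k'}(e_{k'})$,
extended by zero to $F_j$. Then $v$ is fixed by $G_j$, and
\[
p_j\pi_k(b)p_j=v\,p_j\pi(\widehat b)p_j,\qquad b\in B_k.
\]
The claim now follows from Lemma \ref{bal} (iii).

By Lemma \ref{ranks} (i) and (P3) we may increase $J$ so that, in addition,
\begin{equation}\label{nonzero}
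q_jh_{i,j-1}\neq0\quad\text{and}\quad q_jh_{i,j}\neq0
\qquad\text{for all }j\geq J\text{ and all }i.
\end{equation}
These operators are projections, since $q_j$ commutes with $G_j$.

\medskip\noindent
\emph{Step 2: decomposing $E_j$.}
For $j\geq J$ put
\[
C_{k,j}=p_j\pi_k(B_k)p_j\subseteq\cB(E_j).
\]
This self-adjoint subspace is finite-dimensional, so it is spanned by the
$p_j\pi_k(b_{k,s})p_j$. By Lemma \ref{bal} (i) it is invariant under $G_j$. By
Proposition \ref{compress}, linearity, and continuity, the subspaces
$C_{1,j},\ldots,C_{m,j}$ commute with one another, and
\[
p_j\pi(b_1\otimes\cdots\otimes b_m)p_j=\prod_{k=1}^mp_j\pi_k(b_k)p_j.
\]
Their products therefore span $p_j\pi(B)p_j$. Since $B$ is hereditary it contains
$a\cA a$, and so (P4) gives
\[
p_j\pi(B)p_j\supseteq\pi(a)\cB(F_j)\pi(a)=\cB(E_j).
\]

Let $\widetilde C_{k,j}$ be the $*$-algebra generated by $C_{k,j}$. These algebras
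commute and together generate $\cB(E_j)$. Each therefore has centre $\mathbb{C}q_j$ and
is a full matrix algebra, and multiplication is an isomorphism
$\bigotimes_k\widetilde C_{k,j}\to\cB(E_j)$. The subspace $\bigotimes_kC_{k,j}$ is
already mapped onto $\cB(E_j)$, so a dimension count gives
$C_{k,j}=\widetilde C_{k,j}$. We have shown that
\[
\cB(E_j)\cong C_{1,j}\otimes\cdots\otimes C_{m,j},\qquad
C_{k,j}\cong\mathrm{M}_{\nu(k,j)},
\]
for some natural numbers $\nu(k,j)$. Note also that $C_{k,j}=q_jC_{k,j+1}q_j$.

\medskip\noindent
\emph{Step 3: assigning the circles.}
Fix $i$, $j\geq J$, and $l\in\{j-1,j\}$, and put $h=q_jh_{i,l}$. The circle with index
$(i,l)$ lies in $G_j$, so the derivation $[h,\,\cdot\,]$ preserves each $C_{k,j}$. On
$C_{k,j}$ it is implemented by a self-adjoint element $c_k\in C_{k,j}$. The difference
$h-\sum_kc_k$ is central in $\cB(E_j)$, and after adjusting $c_1$ we have
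\[
h=c_1+\cdots+c_m.
\]
The spectrum of this sum is the sum of the spectra of the $c_k$. If two of the $c_k$
were non-scalar, then $h$ would have at least three eigenvalues. But $h$ is a
projection. Hence $h\in C_{k,j}$ for some $k$.

By (\ref{nonzero}), the projections $q_jh_{i,j-1}$ and $q_jh_{i,j}$ are both non-zero.
They are orthogonal, so neither is scalar, and each lies in exactly one of the factors
$C_{k,j}$. They must lie in the \emph{same} factor, because non-zero elements of
different tensor factors have non-zero product. Denote the index of this factor by
$k(i,j)$.

Now $q_{j+1}h_{i,j}$ belongs to $C_{k(i,j+1),\,j+1}$. Compressing by $q_j$ shows that
$q_jh_{i,j}$ belongs to $C_{k(i,j+1),\,j}$. Thus $k(i,j+1)=k(i,j)$, and $k(i,j)$ does
not depend on $j$. The sets
\[
I_k=\{i\ |\ k(i,J)=k\},\qquad1\leq k\leq m,
\]
are disjoint and have union $\{1,\ldots,n\}$.

\medskip\noindent
\emph{Step 4: counting dimensions.}
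For $j\geq J$ put
\[
R_k=q_{j+1}\prod_{i\in I_k}(1-h_{i,j+1})\in C_{k,j+1}.
\]
By (\ref{fixed}) we have $R_1\cdots R_m=q_j\neq0$. It follows that
$C_{k,j}=q_jC_{k,j+1}q_j$ is isomorphic to $R_kC_{k,j+1}R_k$, whence
\begin{equation}\label{ratio}
\frac{\nu(k,j)}{\nu(k,j+1)}=\frac{\mathrm{rank}(R_k)}{\mathrm{rank}(q_{j+1})}.
\end{equation}
Suppose that $I_k$ is empty. Then $R_k=q_{j+1}$, so the dimension of
$p_j\pi_k(B_k)p_j$ is independent of $j\geq J$. A finite linearly independent set of
operators has linearly independent compressions to $F_j$ for large $j$, and $\pi_k$ is
faithful. So $B_k$ is finite-dimensional, contrary to hypothesis. Every $I_k$ is
therefore non-empty, and this proves (i).

For (ii), note that $q=\pi(1_B)$. The projections
$P=p_{j+1}\prod_{i\in I_k}(1-h_{i,j+1})$ and $p_{j+1}$ commute with $q$, and with
$\pi(\cA_j)$ by (P3). For large $j$, Lemma \ref{ranks} (ii) gives
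\[
\mathrm{rank}(R_k)=\tau(1_B)\,\mathrm{rank}(P),\qquad
\mathrm{rank}(q_{j+1})=\tau(1_B)N_{j+1}.
\]
The right hand side of (\ref{ratio}) then equals
$\prod_{i\in I_k}n^{(i)}_j/n^{(i)}_{j+1}$. Hence there is a positive rational number
$\kappa_k$ such that
\[
\nu(k,j)=\kappa_k\prod_{i\in I_k}n_j^{(i)}\qquad\text{for all large }j.
\]
Finally, let $e\in B_k$ be a projection. The spectral projection of
$p_j\pi(e)p_j\in C_{k,j}$ for the interval $(1/2,1]$ belongs to $C_{k,j}$. For large
$j$ it has rank $\tau(e)N_j$, again by Lemma \ref{ranks} (ii). Its normalised trace in
$\cB(E_j)$ is thus $\tau(e)/\tau(1_B)$. As it lies in a factor isomorphic to
$\mathrm{M}_{\nu(k,j)}$, this number is an integer multiple of $1/\nu(k,j)$.
\end{proof}

\begin{cors}\label{exact}
If $(A^{(1)},\ldots,A^{(n)})$ has rapid dimension growth, then
\[
\tl(A^{(1)}\otimes\cdots\otimes A^{(n)})=n.
\]
In particular, a Villadsen algebra with $D_j/n_{j+1}^4\to\infty$ is tensorially prime,
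as is every $C^*$-algebra stably isomorphic to it.
\end{cors}

\begin{proof}
The length is at least $n$ by definition. It is at most $n$ by Proposition
\ref{basic} (iii) and Theorem \ref{main} (i).
\end{proof}

\section{Range and unique factorisation}\label{unique}

Let $\Sigma$ be a non-empty set of prime numbers. Choose a sequence $(k_j)$ in $\Sigma$
which takes each value in $\Sigma$ infinitely often and satisfies
$k_j\leq\max\{j,\min\Sigma\}$. Let $A_\Sigma$ be a Villadsen algebra built from Hopf
bundles, with
\[
n_j=k_1k_2\cdots k_j,\qquad D_j=2^{j^2}.
\]
Since $\log n_j=O(j\log j)$, every finite tuple of these algebras has rapid dimension
growth. Repetitions are allowed.

\begin{thms}\label{range}
For every $n\in\mathbb{N}\cup\{\infty\}$ there is a simple unital AH algebra with
unique trace and tensor length $n$.
\end{thms}

\begin{proof}
For finite $n$ take $A_\Sigma^{\otimes n}$, and apply Lemma \ref{simple} and Corollary
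\ref{exact}. For $n=\infty$ take a UHF algebra.
\end{proof}

The case $n=2$, together with Proposition \ref{basic} (ii), answers the question raised
in the section on tensor factorisation in \cite{To1}.

\begin{cors}
There is a simple unital AH algebra with unique trace which is not tensorially prime,
and yet is not stably isomorphic to any infinite tensor product of simple, unital, and
non-type-I $C^*$-algebras.
\end{cors}

The traces of projections in $A_{\Sigma_1}\otimes\cdots\otimes A_{\Sigma_n}$ generate
a group which depends only on the union of the $\Sigma_i$. The second part of Theorem
\ref{main} nevertheless recovers the individual sets.

\begin{thms}\label{upf}
The algebras $A_\Sigma$ are tensorially prime. The products
\[
A_{\Sigma_1}\otimes\cdots\otimes A_{\Sigma_n}\quad\text{and}\quad
A_{\Sigma'_1}\otimes\cdots\otimes A_{\Sigma'_m}
\]
are stably isomorphic if and only if $m=n$ and the lists $(\Sigma_i)$ and
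$(\Sigma'_k)$ agree up to a permutation.
\end{thms}

\begin{proof}
Primeness is contained in Corollary \ref{exact}, and the ``if'' statement is clear.
Suppose that the products are stably isomorphic. Corollary \ref{exact} gives $m=n$. The
second product is unital, and so is isomorphic to a corner of a matrix algebra over the
first. Apply Theorem \ref{main} (ii) with $B_k=A_{\Sigma_k'}$. The $I_k$ are
singletons, say $I_k=\{\sigma(k)\}$ for a permutation $\sigma$.

The restriction of $\tau/\tau(1_B)$ to $B_k$ is the unique tracial state of $B_k$. By
Lemma \ref{simple}, for each $p\in\Sigma_k'$ there are projections in $B_k$ whose
traces have arbitrarily high powers of $p$ in their denominators. If
$p\notin\Sigma_{\sigma(k)}$, then $p$ divides none of the ranks of
$A_{\Sigma_{\sigma(k)}}$, and so the numerator of $\kappa_k$ would be divisible by
every power of $p$. Hence $\Sigma'_k\subseteq\Sigma_{\sigma(k)}$.

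By symmetry there is a permutation $\rho$ with $\Sigma_i\subseteq\Sigma'_{\rho(i)}$ for
all $i$. Thus
\[
\Sigma'_k\subseteq\Sigma_{\sigma(k)}\subseteq\Sigma'_{\rho\sigma(k)},\qquad
1\leq k\leq n.
\]
Since $\rho\sigma$ has finite order, all of these inclusions are equalities.
\end{proof}

\section{The tensor length and the growth rank}\label{growth}

By Proposition \ref{basic} (ii), an algebra whose tensor powers all have finite length
has infinite growth rank. This applies to the $A_\Sigma$. We close by showing that
polynomial dimension growth already suffices for primeness.

For $\delta\in\mathbb{N}$, let $V_\delta$ be a Villadsen algebra built from Hopf
bundles, with $n_j=2^j$ and $D_j=2^{\delta j}$. The example in the introduction is
$V_5$. We use two known theorems. First, a simple, unital, and infinite-dimensional AH
algebra with slow dimension growth is $\cZ$-stable (\cite{To2}, \cite{W}). Second, let
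$e$ and $f$ be projections in a simple, unital, exact, stably finite, and $\cZ$-stable
$C^*$-algebra, with $\tau(e)<\tau(f)$ for all tracial states $\tau$. Then $e$ is
Murray-von Neumann equivalent to a subprojection of $f$ (\cite{R3}).

\begin{thms}
We have $\gr(V_\delta)=\delta+1$, and
\[
\tl(V_\delta^{\otimes n})=\begin{cases}n,&4n<\delta,\\ \infty,&n>\delta.\end{cases}
\]
In particular, for every $g\in\{6,7,\ldots\}\cup\{\infty\}$ there is a tensorially
prime, simple, and unital AH algebra with unique trace and growth rank $g$.
\end{thms}

\begin{proof}
If $4n<\delta$, then the tuple consisting of $n$ copies of $V_\delta$ has rapid
dimension growth, and Corollary \ref{exact} applies.

The $j$th building block of $V_\delta^{\otimes n}$ has rank $2^{nj}$, and its spectrum
has dimension at most $4n2^{\delta j}$. If $n>\delta$, then $V_\delta^{\otimes n}$ has
slow dimension growth. It is therefore $\cZ$-stable and has infinite length.

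It remains to show that $\cA=V_\delta^{\otimes\delta}$ is not $\cZ$-stable. Use the
notation of section \ref{vill} with $r=1$, and the basis from the proof of Proposition
\ref{balance}. The space $F_0$ is spanned by a single basis vector $\Omega$, and every
other basis vector $\eta$ has a non-trivial character $\omega_\eta$. Let $e\in\cA_2$ be
the constant projection onto $F_0$. Then $\tau(e)=4^{-\delta}<\tau(1-e)$, and
$\pi_z(e)\Omega=\Omega$ for all $z$.

If $\cA$ were $\cZ$-stable, there would be $v\in\cA$ with $v^*v=e$ and $vv^*\leq1-e$.
For every $z$, the vector $\pi_z(v)\Omega$ would then be a unit vector orthogonal to
$\Omega$. On the other hand, the function
\[
z\mapsto\langle\pi_z(v)\Omega,\eta\rangle,\qquad\eta\neq\Omega,
\]
transforms by the character $\omega_\eta$. If this character has leading index $(i,l)$,
then $\eta\in F_l$, and there are at most $N_l=2^{\delta l}=D_l$ such $\eta$. By Lemma
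\ref{bu} these functions have a common zero, which is a contradiction.

For the last assertion, take $V_{g-1}$ if $g$ is finite and $A_\Sigma$ otherwise.
\end{proof}

Thus the inequality in Proposition \ref{basic} (i) can be strict: $V_5$ has length one,
while its sixth tensor power has infinite length. We do not know whether the exponent
four in Definition \ref{rapid} is optimal, nor whether a stably finite, simple,
nuclear, and tensorially prime $C^*$-algebra can have growth rank two.

\end{document}
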